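\documentclass[11pt,letterpaper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand*{\Z}{{\mathbb Z}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\cG}{{\mathcal G}}
\newcommand*{\cS}{{\mathcal S}}
\newcommand*{\cW}{{\mathcal W}}
\newcommand*{\cM}{{\mathcal M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{constr}[equation]{Construction}

\begin{document}

\title{Existence of doubling measures supporting a Poincar\'e inequality on complete metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which complete metric spaces carry a doubling measure that supports a $p$-Poincar\'e
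inequality for some finite $p$, and we give a necessary and sufficient condition involving only the
metric. The condition is a packing estimate, along curves, for balls that contain ``barriers'', that is,
sets which cannot be bypassed inside the ball. This is a counterpart for the Poincar\'e inequality of
the existence theorem for doubling measures from~\cite{LS, VK}. For metric trees the condition reduces
to a Carleson condition on the heights of the branches, and we show that it then yields a measure
supporting a $1$-Poincar\'e inequality.
\end{abstract}

\section{Introduction}\label{Sec:1}

Much of first-order analysis on a metric space rests on two assumptions about a measure on it: the
measure is doubling, and it supports a $p$-Poincar\'e inequality for some $1\le p<\infty$. We call such a
measure a \emph{Poincar\'e measure}. These assumptions, introduced in~\cite{HK}, lead to a rich theory of
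Sobolev spaces~\cite{HaK, HKST} and to Cheeger's theorem on the differentiability of Lipschitz
functions~\cite{Ch}. Often, however, only the metric is given and the measure has to be found. For the
first assumption this problem was solved by Vol'berg and Konyagin~\cite{VK} and by Luukkainen and
Saksman~\cite{LS}: a complete metric space carries a doubling measure exactly when it is a doubling
metric space. This leads to the question of which complete metric spaces carry a Poincar\'e measure.

For a \emph{given} doubling measure, the Poincar\'e inequality has been characterized in terms of
modulus~\cite{K}, pencils of curves~\cite{DEKS, FO, Se}, curves avoiding sets of small
measure~\cite{EB1} (see also~\cite{BL}), widths of separating sets~\cite{CC}, and Harnack inequalities,
for which see the recent paper~\cite{EK}. Each of these criteria has the measure in its statement, and there
is no canonical measure to test them on, as one space can carry mutually singular Poincar\'e
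measures~\cite{Sch}. Poincar\'e measures have been constructed on certain inverse limits of
graphs~\cite{CK}, on uniform domains~\cite{BS}, and on uniformized hyperbolic fillings~\cite{BBS}. On the
other hand, the Sierpi\'nski carpet carries none, although it is doubling and quasiconvex;
see~\cite{DGJ}. To our knowledge, no necessary and sufficient condition on the metric was known, even for
trees.

The aim of this paper is to give such a condition. Theorem~\ref{thm:main} treats general spaces, and
Theorem~\ref{thm:main2} gives an explicit and stronger answer for trees. We describe them in turn.

\subsection{Barriers and the existence of the measure}

For a rectifiable curve $\gamma$ and a Borel set $E$, we write $\ell(\gamma)$ for the length of $\gamma$
and $\ell(\gamma\cap E):=\int_\gamma\chi_E\,ds$ for the length it spends in $E$.

\begin{definition}\label{def:barrier}
Let $X$ be a geodesic space, $0<\delta\le1$, and $B$ a ball of radius $r$. A compact set
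$E\subset\overline B$ is a \emph{$\delta$-barrier} in $B$ if there are $a,b\in B$ such that
$\ell(\gamma\cap E)\ge\delta r$ for every rectifiable curve $\gamma$ joining $a$ to $b$ inside $B$.

We say that $X$ satisfies the \emph{$\delta$-barrier condition} if there is $A\ge1$ with the following
property. Let $x\ne y$, let $B_1,\dots,B_I$ be balls of radii at most $d(x,y)$, repetitions allowed,
and let $E_i$ be a $\delta$-barrier in $B_i$. If $N\ge1$ and $\sum_i\chi_{E_i}\le N$, then some curve
$\gamma$ from $x$ to $y$ satisfies
\begin{equation}\label{eq:BC}
\ell(\gamma)+\frac1N\sum_{i=1}^I\ell(\gamma\cap B_i)\le A\,d(x,y).
\end{equation}
\end{definition}

Thus, if the barriers overlap at most $N$ times, then along some short curve the balls overlap at most
$AN$ times on average. Our first main result is the following.

\begin{theorem}\label{thm:main}
Let $(X,d)$ be a complete doubling geodesic metric space. Then the following are equivalent.
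\begin{enumerate}
\item[\rm(1)] $X$ carries a doubling measure supporting a $p$-Poincar\'e inequality for some $p<\infty$.
\item[\rm(2)] $X$ satisfies the $\delta$-barrier condition for every $0<\delta\le1$.
\item[\rm(3)] $X$ satisfies the $\delta$-barrier condition for $\delta=10^{-6}$.
\end{enumerate}
If {\rm(3)} holds, then $p$ and the constants in {\rm(1)} can be chosen to depend only on $A$ and the
doubling constant of $X$.
\end{theorem}

The proof is completed in Section~\ref{Sec:4}. We have not tried to optimize the number $10^{-6}$.

The hypotheses on $X$ cause no loss of generality. A complete space with a Poincar\'e measure is doubling
and quasiconvex~\cite[Chapter~8]{HKST}, so its length metric is geodesic and bi-Lipschitz equivalent to
the original metric, and Poincar\'e measures are preserved by bi-Lipschitz changes of metric. Hence
\emph{a complete metric space carries a Poincar\'e measure if and only if it is doubling and quasiconvex
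and its length metric satisfies the $10^{-6}$-barrier condition.}

The substance of the theorem is that (3) implies (1). A minimax argument, of the kind used
in~\cite{DEKS, Kel}, attaches two measures to each pair of points. The first, $\nu$, is carried by curves
joining the points, and the second, $\sigma$, gives each barrier at least the $\nu$-mass of its ball. These
measures need not be doubling or comparable to each other, and they change with the pair of points. We
need a single measure that plays both roles at all locations and scales. It is obtained in
Proposition~\ref{prop:main} by a stopping time construction in the manner of the corona
decompositions of~\cite{DS}. The final passage, from curves avoiding small sets to a Poincar\'e inequality, is
due to Eriksson-Bique~\cite{EB1}; we include a short proof of it along the lines of~\cite{EB2}.

\subsection{Metric trees}

By a \emph{metric tree} we mean a geodesic space in which any two points $x\neq y$ are joined by a unique
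arc $[x,y]$. The components of $X\setminus[x,y]$ are called the \emph{branches} off $[x,y]$. The boundary
of a branch $T$ is a single point $p_T\in[x,y]$, and the \emph{height} of $T$ is
$h(T):=\sup_{z\in T}d(z,p_T)$.

\begin{theorem}\label{thm:main2}
Let $X$ be a complete doubling metric tree. Then the following are equivalent.
\begin{enumerate}
\item[\rm(1)] $X$ carries a doubling measure supporting a $p$-Poincar\'e inequality for some $p<\infty$.
\item[\rm(2)] $X$ carries a doubling measure supporting a $1$-Poincar\'e inequality.
\item[\rm(3)] There is $A\ge1$ such that for all $x\ne y$, summing over the branches off $[x,y]$,
\begin{equation}\label{eq:branches}
\sum_T\min\{h(T),d(x,y)\}\le A\,d(x,y).
\end{equation}
\end{enumerate}
\end{theorem}

The branch points may be dense in $X$, and balls may have infinite length. We prove this theorem in
Section~\ref{Sec:5}.

\subsection{Structure of the paper}

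Section~\ref{Sec:2} fixes notation and collects the standard facts we use. In Section~\ref{Sec:3} we
construct measures that have the required properties over finitely many scales, with bounds independent of
the number of scales. We pass to the limit and prove Theorem~\ref{thm:main} in Section~\ref{Sec:4}.
Trees are treated in Section~\ref{Sec:5}, and Section~\ref{Sec:6} gives an example and two remaining
questions.

\section{Preliminaries}\label{Sec:2}

Balls are open and come with a center and a radius, and $\lambda B(x,r):=B(x,\lambda r)$. Curves are
compact, rectifiable, and parametrized by arclength. For a bounded Borel function $g\ge0$ we set
\[
d_g(x,y):=\inf_\gamma\int_\gamma g\,ds,
\]
the infimum being over all curves from $x$ to $y$. We denote by $\cG$ the class of continuous functions
$g:X\to[0,1]$.

\begin{definition}
The space $X$ is \emph{doubling} if there is $D$ such that each ball can be covered by $D$ balls of half
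its radius. A Borel measure $\mu$ is \emph{doubling} if there is $C_\mu$ such that
$0<\mu(2B)\le C_\mu\,\mu(B)<\infty$ for all balls $B$.
\end{definition}

Closed bounded subsets of a complete doubling space are compact. If $Y$ is an $r$-separated subset of
a doubling space, then the number of its points in $B(x,tr)$ grows at most polynomially in $t$, and so
\begin{equation}\label{eq:sum}
\sum_{y\in Y}e^{-d(x,y)/(4r)}\le C(D).
\end{equation}

\begin{definition}
A Borel function $g\ge0$ is an \emph{upper gradient} of $u$ if $|u(x)-u(y)|\le\int_\gamma g\,ds$ for each
curve $\gamma$ with end points $x,y$. A measure $\mu$ supports a \emph{$p$-Poincar\'e inequality} if there
are $C,\lambda\ge1$ such that for all balls $B$ of radius $r$, all continuous $u$, and all upper gradients
$g$ of $u$,
\[
\inf_{c\in\mathbb R}\fint_B|u-c|\,d\mu\le C\,r\left(\fint_{\lambda B}g^p\,d\mu\right)^{1/p}.
\]
\end{definition}

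By a theorem of Keith~\cite[Theorem~2]{K}, if $X$ is complete and $\mu$ is doubling, then it is enough to
verify this inequality for Lipschitz $u$ and bounded continuous $g$.

For a doubling measure $\mu$, let $\cM f(x):=\sup_{B\ni x}\fint_B|f|\,d\mu$. The function $\cM f$ is lower
semicontinuous, and $\cM$ is of weak type $(1,1)$ and bounded on $L^q(\mu)$ for $q>1$. Moreover, there is
$C=C(C_\mu)$ such that if $0<\cM f(x)<\infty$, $R>0$, and $t\ge C_\mu$, then
\begin{equation}\label{eq:maxmax}
\mu\big(\{z\in B(x,R):\cM f(z)>t\,\cM f(x)\}\big)\le \frac Ct\,\mu(B(x,R)).
\end{equation}
Indeed, if a ball of radius at least $R$ meets $B(x,R)$, then its double contains $x$, so the average of
$|f|$ over it is at most $C_\mu\cM f(x)$. Smaller balls meeting $B(x,R)$ lie in $B(x,3R)$,
and~\eqref{eq:maxmax} follows from the weak type estimate for $f\chi_{B(x,3R)}$.

Suppose next that $\mu$ is a Poincar\'e measure on a geodesic space, and fix $q\ge p$ with
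$q>\max\{1,\log_2C_\mu\}$. For bounded Borel $g\ge0$, the function $d_g(x,\cdot)$ is Lipschitz and has $g$
as an upper gradient. The Morrey estimate~\cite[Theorem~5.1]{HaK} therefore gives $C_M,\lambda\ge1$ such
that
\begin{equation}\label{eq:Morrey}
d_g(x,y)\le C_M\,\varrho\left(\fint_{B(x,\lambda\varrho)}g^q\,d\mu\right)^{1/q}
\qquad\text{whenever }d(x,y)\le\varrho.
\end{equation}

\begin{lemma}\label{lem:heavy}
Let $\mu$ be a Poincar\'e measure on a geodesic space and $0<\delta\le1$. There is $c>0$ such that
$\mu(E)\ge c\,\mu(B)$ whenever $E$ is a $\delta$-barrier in $B$.
\end{lemma}

\begin{proof}
Let $B=B(z,r)$, $\varrho=\delta r/(16C_M)$, and $t=\delta/(48C_M)$. Since $\mu$ is doubling, it is enough to
rule out that $\mu(E)\le t^q\mu(B(x,\lambda\varrho))$ for all $x\in B$. Assume that this holds.
By~\eqref{eq:Morrey} with $g=t+\chi_E$, any two points of $B$ at distance at most $\varrho$ are joined by a
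curve $\gamma$ with $\int_\gamma g\,ds\le3C_Mt\varrho$. Thus $\ell(\gamma)<\delta r/4$ and
$\ell(\gamma\cap E)\le\delta\varrho/16$.

Given $a\in B$, follow a geodesic from $a$ to $z$ for a length $\min\{\delta r/4,d(a,z)\}$. Divide what
remains of it into at most $2r/\varrho$ pieces of length at most $\varrho$, and replace each piece by a curve
as above. The resulting curve lies in $B$ and spends length at most $3\delta r/8$ in $E$. So any two points
of $B$ can be joined in $B$ while spending length at most $3\delta r/4$ in $E$, a contradiction.
\end{proof}

\begin{definition}\label{def:nets}
A \emph{system of nets} consists of integers $k_0\le n$ with $2^{-k_0}<\diam X$ and of nested sets
$V_{k_0}\subset\dots\subset V_{n+1}$, where $V_k$ is a maximal $2^{-k}$-separated subset of $X$. A
\emph{vertex} of level $k$, $k_0\le k\le n$, is a pair $v=(z_v,k)$ with $z_v\in V_k$. For such $v$ and
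$g\in\cG$ we set
\[
r_v:=2^{-k},\quad B_v:=B(z_v,6r_v),\quad N(v):=V_{k+1}\cap B_v,\quad
\Delta_g(v):=\max_{\substack{a,b\in N(v)\\ a\ne b}}\frac{d_g(a,b)}{d(a,b)}.
\]
\end{definition}

Each point of $X$ is at distance less than $2^{-k}$ from $V_k$. If $X$ is geodesic, then there is a point at
distance $r_v/2$ from $z_v$, and hence a point $b\in N(v)$ with $0<d(b,z_v)<r_v$. Consequently
\begin{equation}\label{eq:one}
0\le\Delta_g(v)\le1,\qquad\text{and }\ \Delta_g(v)=1\ \text{ if }g=1\text{ on }B(z_v,r_v).
\end{equation}

\noindent{\bf Standing assumptions:} \emph{From now on, $X$ is a complete geodesic space with more than one
point, and it is doubling with constant $D$. We let $M_0=M_0(D)$ be a bound for the number of pairs of
points in any set $N(v)$.}

\section{Construction of the measures $m_e$}\label{Sec:3}

We first convert the barrier condition into a statement about pairs of measures.

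\begin{lemma}\label{lem:minimax}
Suppose that $X$ satisfies the $\delta$-barrier condition, and let $d=d(x,y)>0$. Then there are measures
$\nu,\sigma$ of mass at most $A$, supported in $\{z:d(x,z)\le(A+2)d\}$, such that for all $g\in\cG$:
\begin{enumerate}
\item[\rm(i)] $d_g(x,y)\le d\int g\,d\nu$;
\item[\rm(ii)] if $B$ is a ball of radius $r\le d$ containing points $a,b$ with $d_g(a,b)>\delta r$, then
$\nu(B)\le\int_{\overline B}g\,d\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z_1$ and $Z_2$ be the closed balls about $x$ of radii $Ad$ and $(A+2)d$. Let $\mathcal K$ be the set of
pairs $(\nu,\sigma)$ of measures on $Z_1$ and $Z_2$, respectively, that have mass at most $A$ and satisfy
(i). This set is convex and weak* compact. For a curve $\gamma$ from $x$ to $y$ with $\ell(\gamma)\le Ad$,
the measure $\nu_\gamma(F):=\ell(\gamma\cap F)/d$ is an admissible first component.

We claim that some pair in $\mathcal K$ satisfies
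\begin{equation}\label{eq:dom}
\nu(B)\le\sigma(E)\quad\text{for each ball $B$ of radius at most $d$ and each $\delta$-barrier $E$ in $B$.}
\end{equation}
Only balls meeting $Z_1$ matter, and their barriers lie in $Z_2$. As $B$ is open and $E$ is compact, the
affine function $\nu(B)-\sigma(E)$ is lower semicontinuous on $\mathcal K$. By compactness it is thus enough
to consider finitely many pairs $(B_i,E_i)$. By the minimax theorem~\cite{Si},
\[
\min_{\mathcal K}\max_i\big(\nu(B_i)-\sigma(E_i)\big)
=\sup_{c}\min_{\mathcal K}\sum_ic_i\big(\nu(B_i)-\sigma(E_i)\big),
\]
where $c$ ranges over probability vectors. To see that the right-hand side is at most $0$, we may assume by
continuity and scaling that the $c_i$ are nonnegative integers, not all zero. Let $N$ be the maximum of
$\sum_ic_i\chi_{E_i}$, attained at $\zeta\in Z_2$. Apply the barrier condition with $(B_i,E_i)$ repeated
$c_i$ times to get a curve $\gamma$, and let $\sigma$ be the point mass of size $A$ at $\zeta$. Then
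$\sum_ic_i\nu_\gamma(B_i)\le AN=\sum_ic_i\sigma(E_i)$, which proves the claim.

We now deduce (ii) from~\eqref{eq:dom}. The function $u=d_g(a,\cdot)$ is $1$-Lipschitz with upper gradient
$g$. Given $\eps>0$, choose $\eta>0$ such that $u(b)-2\eta\ge\delta r$ and such that
$|g(z)-g(z')|\le\eps$ for all $z,z'\in\overline B$ with $d(z,z')\le\eta$. For $0\le t\le1$ consider the
compact set
\[
E_t:=\big\{z\in\overline B:\ \dist\big(u(z),\eta(\Z+t)\big)\le\tfrac\eta2(g(z)+\eps)\big\}.
\]
Let $\gamma$ join $a$ to $b$ in $B$. At least $u(b)/\eta-2$ numbers $c\in\eta(\Z+t)$ lie in
$[\eta/2,u(b)-\eta/2]$; for each of them pick $s_c$ with $u(\gamma(s_c))=c$. Since $u\circ\gamma$ is
$1$-Lipschitz, the intervals $|s-s_c|<\eta/2$ are pairwise disjoint and lie in the domain of $\gamma$. On
such an interval $|u(\gamma(s))-c|\le\frac\eta2(g(\gamma(s))+\eps)$, so $\gamma(s)\in E_t$. Hence
$\ell(\gamma\cap E_t)\ge u(b)-2\eta$, and $E_t$ is a $\delta$-barrier in $B$. By~\eqref{eq:dom} and
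Fubini's theorem,
\[
\nu(B)\le\int_0^1\sigma(E_t)\,dt\le\int_{\overline B}(g+\eps)\,d\sigma.
\]
Letting $\eps\to0$ gives (ii).
\end{proof}

\begin{definition}\label{def:two}
Let $0\le\theta\le\frac1{80}$ and $A_1\ge1$. We say that $X$ has the \emph{$(\theta,A_1)$-two-measure
property} if for each system of nets and each vertex $e$ there are measures $\nu,\sigma$ of mass at most
$A_1$, concentrated in $A_1B_e$, such that for all $g\in\cG$,
\begin{align}
\Delta_g(e)&\le\int g\,d\nu,\label{eq:S1}\\
(\Delta_g(v)-\theta)\,\nu(250B_v)&\le\int_{300B_v}g\,d\sigma
\qquad\text{for all vertices $v$ with }r_v\le2^{-12}r_e.\label{eq:S2}
\end{align}
\end{definition}

\begin{lemma}\label{lem:two}
The $10^{-6}$-barrier condition implies the $(\frac1{80},A_1)$-two-measure property, with $A_1$ depending
only on $A$ and $D$.
\end{lemma}

\begin{proof}
Sum the measures from Lemma~\ref{lem:minimax} over all pairs of distinct points $x,y\in N(e)$. These satisfy
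$r_e/2\le d(x,y)<12r_e$, so the bounds on masses and supports and~\eqref{eq:S1} are clear. If
$r_v\le2^{-12}r_e$, then the radius $1500r_v$ of $250B_v$ is at most $r_e/2$. If also
$\Delta_g(v)>\frac1{80}$, then this ball contains points $a,b$ with
$d_g(a,b)>r_v/160>10^{-6}\cdot1500r_v$. So~\eqref{eq:S2} follows from (ii) and~\eqref{eq:one}.
\end{proof}

The next proposition replaces the two measures in~\eqref{eq:S2} by one. We use the notation
\[
\psi_v(x):=\exp\big(-\kappa\,d(x,z_v)/r_v\big),
\]
where $\kappa\ge2$ is fixed in Construction~\ref{con:stop}. In the rest of this section, constants implied by
$\lesssim$ depend only on $D$ and $A_1$.

\begin{prop}\label{prop:main}
Suppose that $X$ has the $(\theta,A_1)$-two-measure property, and let $\Lambda=2A_1+302$. There are $M$,
$M'$ and $C_2$, depending only on $D$ and $A_1$, such that for each system of nets and each vertex $e$ there
is a measure $m_e$ satisfying, for all $g\in\cG$:
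\begin{enumerate}
\item[\rm(a)] $\Delta_g(e)\le\int_{\Lambda B_e}g\,dm_e$;
\item[\rm(b)] $m_e(X)\le M$ and $\int\psi_e^{-3/2}\,dm_e\le M'$;
\item[\rm(c)] $(\Delta_g(v)-4\theta)\,m_e(B_v)\le C_2\int_{2\Lambda B_v}g\,dm_e$ for each vertex $v$ with
$r_v<r_e$.
\end{enumerate}
\end{prop}

The measure $m_e$ will be a superposition of measures $m_w$ with $r_w<r_e$, placed at the scales where $\nu$
stops being comparable to $\nu+\sigma$. Property (c) forces $m_e$ to charge every ball $B_v$ with $r_v<r_e$,
so we give the coefficients of the superposition exponential tails.

\begin{constr}\label{con:stop}
Fix a system of nets and a vertex $e$ with $r_e>2^{-n}$. Let $\nu,\sigma$ be as in Definition~\ref{def:two},
and let $\tau:=\nu+\sigma$. Choose $C_0=C_0(D)\geq 1$ so that no point lies in more than $C_0/14$ of the
balls $2B_w$ of any one level, and set
\[
K:=24C_0A_1,\qquad \kappa:=2+2\log(2K).
\]
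We call a vertex $v$ \emph{coarse} if $2^{-12}r_e<r_v<r_e$, and \emph{fine} if $r_v\le2^{-12}r_e$. A fine
vertex $v$ is \emph{deficient} if $\tau(50B_v)>K\nu(250B_v)$. Define
\[
s(x):=\max\Big(\{2^{-n-1}\}\cup\big\{2r_v-\tfrac1{100}d(x,z_v):v\text{ deficient}\big\}\Big).
\]
For each $x$ only finitely many of these numbers are positive. The function $s$ is $\frac1{100}$-Lipschitz,
and $2^{-n-1}\le s\le r_e/4$. Let $\rho(x)$ be the integer power of $2$ with $\rho(x)/2\le s(x)<\rho(x)$;
then $2^{-n}\le\rho\le r_e/2$.

Let $\cW$ be the set of vertices $w$ for which there is $x\in B(z_w,r_w)$ with $\rho(x)=r_w$. Let $\cS$
consist of $\cW$ and all coarse vertices. For each vertex $v$ with $r_v<r_e$ we set
\begin{equation}\label{eq:beta}
\beta_v:=\sum_{w\in\cS,\ r_w=r_v}\tau(2B_w)\,\psi_v(z_w).
\end{equation}
Finally, a fine vertex $v$ is called \emph{interior} if $s<r_v/2$ on $300B_v$. We put
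$\nu_v:=\nu(250B_v)$ if $v$ is interior, and $\nu_v:=0$ otherwise.
\end{constr}

\begin{lemma}\label{lem:stop}
In the setting of Construction~\ref{con:stop}, the following hold.
\begin{enumerate}
\item[\rm(i)] If $w\in\cW$, then $r_w/4<s<2r_w$ on $2B_w$. Moreover, $\sum_{w\in\cS}\chi_{2B_w}\le C_0$.
\item[\rm(ii)] The union of the balls $2B_w$ with $w\in\cW$ and $r_w>2^{-n}$ has $\nu$-measure at most
$2A_1/K$.
\item[\rm(iii)] If $r=r_v$ for a fine vertex $v$ and $s(x)<r$, then
$\tau(B(x,14r))\le2K\,\tau(B(x,7r))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\in\cW$, and let $x\in B(z_w,r_w)$ satisfy $r_w/2\le s(x)<r_w$. Since $2B_w\subset B(x,13r_w)$, the
Lipschitz bound on $s$ gives the first part of (i). So the balls $2B_w$, $w\in\cW$, that contain a given
point come from at most three levels. There are at most eleven coarse levels, and (i) follows.

If in addition $r_w>2^{-n}$, then $s(x)>2^{-n-1}$, so some deficient $v$ satisfies
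$2r_v-\frac1{100}d(x,z_v)\ge r_w/2$. Then $r_w\le4r_v$ and $d(x,z_v)\le200r_v$, whence $2B_w\subset50B_v$.
By the $5B$-covering lemma there are deficient vertices $v_i$ such that the balls $50B_{v_i}$ are disjoint
and the balls $250B_{v_i}$ cover the set in (ii). Its $\nu$-measure is therefore at most
$K^{-1}\sum_i\tau(50B_{v_i})\le2A_1/K$.

For (iii), take a vertex $w$ with $r_w=r$ and $d(x,z_w)<r$. It is not deficient, since otherwise $s(x)>r$.
Applying~\eqref{eq:S2} and~\eqref{eq:one} to a function in $\cG$ that equals $1$ on $B(z_w,r)$ and vanishes
outside $B_w$, we get $\nu(250B_w)\le2\sigma(B_w)$. Hence
\[
\tau(B(x,14r))\le\tau(50B_w)\le K\nu(250B_w)\le2K\,\tau(B(x,7r)).\qedhere
\]
\end{proof}

The next lemma reroutes curves through the points $z_w$, $w\in\cW$. Choose $\varphi_w\in\cG$ with
$\chi_{B_w}\le\varphi_w\le\chi_{2B_w}$, and for $g\in\cG$ set
\begin{equation}\label{eq:gtilde}
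\widetilde g:=\max_{w\in\cW}\Delta_g(w)\,\varphi_w.
\end{equation}
The family of balls $2B_w$ is locally finite, so $\widetilde g\in\cG$.

\begin{lemma}\label{lem:chain}
If $v$ is a vertex such that $s<r_v/2$ on $B_v$, then $\Delta_g(v)\le4\Delta_{\widetilde g}(v)$. In
particular, this holds for $v=e$ and for all interior vertices.
\end{lemma}

\begin{proof}
Let $a,b\in N(v)$ be distinct, and let $\gamma:[0,L]\to X$ join $a$ to $b$. We have
$\rho(a),\rho(b)\le r_v/2\le L$. Define $0=t_0<t_1<\dots<t_J=L$ as follows, writing
$\rho_j=\rho(\gamma(t_j))$. If $L-t_j\ge3\rho_j$, then $t_{j+1}=t_j+\rho_j$; otherwise $t_{j+1}=L$. The
Lipschitz bound on $s$ gives $\rho_j/2\le\rho_{j+1}\le2\rho_j$. It follows by induction that
$\rho_j\le t_{j+1}-t_j<3\rho_j$ for all $j<J$.

Choose vertices $w_j$ with $r_{w_j}=\rho_j$ whose centers $z_j$ satisfy $d(z_j,\gamma(t_j))<\rho_j$. Then
$w_j\in\cW$. Since the nets are nested, we can take $z_0=a$ and $z_J=b$. For $j<J$ we have
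\[
d(z_j,z_{j+1})<3\rho_j+(t_{j+1}-t_j)\le\min\{6\rho_j,\,4(t_{j+1}-t_j)\}.
\]
Thus $z_j,z_{j+1}\in N(w_j)$. Also $\gamma([t_j,t_{j+1}])\subset B_{w_j}$, and on this ball
$\widetilde g\ge\Delta_g(w_j)$. Therefore
\[
d_g(a,b)\le\sum_{j<J}\Delta_g(w_j)\,d(z_j,z_{j+1})\le4\int_\gamma\widetilde g\,ds.
\]
Taking the infimum over $\gamma$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:tails}
There is $C_1\ge1$, depending only on $D$ and $A_1$, such that
\begin{equation}\label{eq:total}
\sum_{r_w<r_e}\beta_w\,\psi_e(z_w)^{-3/2}\le C_1.
\end{equation}
Moreover, for each vertex $v$ with $r_v<r_e$,
\begin{equation}\label{eq:demand}
\sum_{r_w\le r_v}\beta_w\,\psi_v(z_w)^{3/2}\lesssim\beta_v+\nu_v.
\end{equation}
\end{lemma}

\begin{proof}
If $r_w\le r_v/2$, then the triangle inequality gives
$\psi_v(z)^{\pm3/2}\le\psi_v(z_w)^{\pm3/2}\psi_w(z)^{-3/4}$ for all $z$. So by~\eqref{eq:sum},
\begin{equation}\label{eq:conv}
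\sum_{w':\ r_{w'}=r_w}\psi_w(z_{w'})\,\psi_v(z_{w'})^{\pm3/2}\lesssim\psi_v(z_w)^{\pm3/2}.
\end{equation}
Taking $v=e$, we bound the sum in~\eqref{eq:total} by a constant times
$\sum_{w\in\cS}\tau(2B_w)\psi_e(z_w)^{-3/2}$. As $\tau$ is concentrated in $A_1B_e$,
Lemma~\ref{lem:stop}(i) now gives~\eqref{eq:total}.

We turn to~\eqref{eq:demand}, and write $r=r_v$. If $r_w=r$, then $\beta_w\psi_v(z_w)\le\beta_v$ by the
triangle inequality. By~\eqref{eq:sum}, these terms contribute at most a constant times $\beta_v$.
By~\eqref{eq:conv} and Lemma~\ref{lem:stop}(i), the remaining terms satisfy
\[
\sum_{r_w<r}\beta_w\,\psi_v(z_w)^{3/2}\lesssim\sum_{w\in\cS,\ r_w<r}\tau(2B_w)\,\psi_v(z_w)^{3/2}
\lesssim\int_Y\psi_v^{3/2}\,d\tau,\qquad Y:=\bigcup_{w\in\cS,\ r_w<r}2B_w.
\]
If $v$ is coarse, then its entire level lies in $\cS$, and so $\int_X\psi_v\,d\tau\lesssim\beta_v$. This
settles the coarse case.

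Now let $v$ be fine. Then the vertices defining $Y$ belong to $\cW$, so $s<r$ on $Y$. Let
$f(y):=\tau(B(y,7r))$. We claim that
\begin{equation}\label{eq:claim}
f(y)\,\psi_v(y)^{3/2}\lesssim e^{-d(y,z_v)/r}(\beta_v+\nu_v)\qquad\text{for }y\in Y.
\end{equation}
Summing this over a maximal $r$-separated subset of $Y$ and using~\eqref{eq:sum} will complete the proof.

If $v$ is interior, let $\xi=z_v$. Otherwise choose $\xi\in300B_v$ with $s(\xi)\ge r/2$. Travel along a
geodesic from $y$ to $\xi$. Let $x$ be the first point at which $s\ge r/2$, and let $x=\xi$ if there is no
such point. Then $s<r$ on the geodesic from $y$ to $x$. Applying Lemma~\ref{lem:stop}(iii) along it, in steps
of length at most $r$, and recalling the choice of $\kappa$, we obtain
\[
f(y)\le(2K)^{1+d(x,y)/r}f(x)\lesssim e^{-d(y,z_v)/r}\,\psi_v(y)^{-1/2}f(x).
\]
Suppose first that $s(x)\ge r/2$. Then $\rho(x)=r$, so there is $w\in\cW$ with $r_w=r$ and $d(x,z_w)<r$.
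Since $d(z_w,z_v)\le d(y,z_v)+3601r$, it follows from~\eqref{eq:beta} that
\[
f(x)\le\tau(2B_w)\le\beta_v\,\psi_v(z_w)^{-1}\lesssim\beta_v\,\psi_v(y)^{-1}.
\]
Suppose next that $s(x)<r/2$. Then $v$ is interior and $x=z_v$. In particular $v$ is not deficient, so
$f(x)\le\tau(50B_v)\le K\nu_v$. In both cases~\eqref{eq:claim} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Set
\[
\eps:=\frac1{3C_1},\qquad M:=12C_0A_1M_0,\qquad M':=\max\{25C_1^2M,\ \exp(18\kappa)M_0\}.
\]
We argue by induction on $r_e$. If $r_e=2^{-n}$, choose a geodesic joining each pair of distinct points of
$N(e)$, and let $m_e$ be the sum of their length measures, each normalized to have mass $1$. This measure is
concentrated in $2B_e$ and has mass at most $M_0$. So (a) and (b) hold, and (c) is vacuous.

Now let $r_e>2^{-n}$, and suppose that $m_w$ has been constructed whenever $r_w<r_e$. With the notation of
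Construction~\ref{con:stop}, define
\[
m_e:=\sum_{r_w<r_e}\alpha_w\,m_w,\qquad\text{where }\ \alpha_w:=4\nu(2B_w)\chi_\cW(w)+\eps\beta_w.
\]
Since $\tau(2B_w)\le\beta_w$ for $w\in\cW$, we have $\eps\beta_w\le\alpha_w\le5\beta_w$ for all $w$.

\smallskip
\emph{Proof of} (a). If $r_w<r_e$ and $\nu(2B_w)>0$, then
$\Lambda B_w\subset(A_1+1+\Lambda/2)B_e\subset\Lambda B_e$. So Lemma~\ref{lem:chain}, \eqref{eq:S1}, and
property (a) of the measures $m_w$ give
\[
\Delta_g(e)\le4\int\widetilde g\,d\nu\le4\sum_{w\in\cW}\nu(2B_w)\,\Delta_g(w)\le\int_{\Lambda B_e}g\,dm_e.
\]

\emph{Proof of} (b). We use the bound $m_w(X)\le M_0$ when $r_w=2^{-n}$, and $m_w(X)\le M$ otherwise. By
Lemma~\ref{lem:stop}(i), (ii) and~\eqref{eq:total},
\[
m_e(X)\le4C_0A_1M_0+4C_0\frac{2A_1}KM+\eps C_1M=M.
\]
For $r_w\le r_e/2$, the triangle inequality and the Cauchy--Schwarz inequality give
\[
\int\psi_e^{-3/2}\,dm_w\le\psi_e(z_w)^{-3/2}\int\psi_w^{-3/4}\,dm_w\le\psi_e(z_w)^{-3/2}\sqrt{MM'}.
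\]
Hence $\int\psi_e^{-3/2}\,dm_e\le5C_1\sqrt{MM'}\le M'$ by~\eqref{eq:total}.

\smallskip
\emph{Proof of} (c). Fix $v$ with $r_v<r_e$. We may assume that $\omega:=\Delta_g(v)-4\theta>0$. Write
$m_e=m'+m''$, where $m'$ is the sum of the terms with $r_w>r_v$ and $m''$ is the sum of those with
$r_w\le r_v$. The inequality in (c) is linear in the measure, so by induction it holds for $m'$. It remains
to prove it for $m''$. We do so using only properties (a) and (b) of the measures $m_w$, which is what keeps
$C_2$ from growing in the induction.

If $r_w\le r_v$, then $\psi_w\lesssim\psi_v(z_w)$ on $B_v$, so (b) gives
$m_w(B_v)\lesssim\psi_v(z_w)^{3/2}$. Thus by~\eqref{eq:demand},
\begin{equation}\label{eq:mpp}
m''(B_v)\lesssim\beta_v+\nu_v.
\end{equation}
By property (a) of $m_v$,
\[
\omega\beta_v\le\eps^{-1}\alpha_v\,\Delta_g(v)\le\eps^{-1}\int_{\Lambda B_v}g\,dm''.
\]
The term $\nu_v$ vanishes unless $v$ is interior. In that case let $\cW_v$ be the set of $w\in\cW$ for which
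$2B_w$ meets $300B_v$. For such $w$, Lemma~\ref{lem:stop}(i) gives $r_w/4<r_v/2$. So $r_w\le r_v$ and
$\Lambda B_w\subset2\Lambda B_v$. By Lemma~\ref{lem:chain}, \eqref{eq:S2} applied to $\widetilde g$, and
property (a) of the measures $m_w$,
\[
\omega\nu_v\le4(\Delta_{\widetilde g}(v)-\theta)\,\nu(250B_v)
\le4\sum_{w\in\cW_v}\sigma(2B_w)\,\Delta_g(w)\le4\eps^{-1}\int_{2\Lambda B_v}g\,dm''.
\]
Together with~\eqref{eq:mpp}, these estimates show that $\omega\,m''(B_v)\le C\int_{2\Lambda B_v}g\,dm''$,
where $C$ depends only on $D$ and $A_1$. We take this constant as $C_2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{Sec:4}

Clearly (2) implies (3). We begin with the shorter of the other two implications.

\begin{proof}[Proof of Theorem~\ref{thm:main}: {\rm(1)} implies {\rm(2)}]
Let $\mu$ be a Poincar\'e measure, and let $x,y,B_i,E_i,N$ be as in Definition~\ref{def:barrier}. With $q$
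and $\lambda$ as in~\eqref{eq:Morrey}, set $B_0:=B(x,\lambda d(x,y))$ and $W:=N^{-1}\sum_i\chi_{B_i}$. Let
$\phi\ge0$ vanish outside $B_0$ and have norm $1$ in $L^{q/(q-1)}(\mu)$. If $B_i$ meets $B_0$, then
$E_i\subset3B_0$, and Lemma~\ref{lem:heavy} gives
\[
\int_{B_i}\phi\,d\mu\le\mu(2B_i)\inf_{E_i}\cM\phi\le C\int_{E_i}\cM\phi\,d\mu.
\]
Here and in the rest of this proof, $C$ depends only on $\delta$ and the constants of $\mu$. Summing over
$i$,
\[
\int W\phi\,d\mu\le C\int_{3B_0}\cM\phi\,d\mu\le C\mu(B_0)^{1/q}.
\]
By duality, $\fint_{B_0}W^q\,d\mu\le C$. Now~\eqref{eq:Morrey} gives $d_{1+W}(x,y)\le C\,d(x,y)$, which
yields a curve satisfying~\eqref{eq:BC}.
\end{proof}

For the converse, assume that $X$ has the $(\theta,A_1)$-two-measure property. In the rest of this section
all constants depend only on $D$ and $A_1$. We first define the measure.

Take a sequence of systems of nets with $n\to\infty$. If $X$ is unbounded, let $k_0\to-\infty$; otherwise fix
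$k_0$ with $\frac12\diam X\le2^{-k_0}<\diam X$. For each system let $m=m_e$, where $e$ is any vertex of level
$k_0$. By Proposition~\ref{prop:main}(a), $m\ne0$.

Fix a finite $r$ with $0<r\le2\diam X$, and let $\varrho=2^{-k}$ satisfy $r/200<\varrho\le r/100$. We have
$k_0<k\le n$ for all but finitely many of the systems, and we consider only these. Given $x\in X$, choose a
vertex $v$ of level $k$ with $d(x,z_v)<\varrho$. Apply Proposition~\ref{prop:main}(c) to a function that
equals $1$ on $B(x,2\varrho)$ and vanishes outside $B(x,5\varrho/2)$. By~\eqref{eq:one}, this gives
$m(B(x,5\varrho))\le2C_2\,m(B(x,5\varrho/2))$. Iterating along geodesics, we see that every ball of radius
$5\varrho/2$ has positive measure and, since $X$ is doubling, that
\begin{equation}\label{eq:doubling}
m(B(x,2r))\lesssim m(B(y,5\varrho/2))\qquad\text{whenever }d(x,y)\le2r.
\end{equation}

Now let $d(x,y)\le r$, and let $x',y'\in V_k$ be at distance less than $\varrho$ from $x,y$, respectively.
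Following a geodesic from $x$ to $y$, we find vertices $v_0,\dots,v_J$ of level $k$, with $J\le r/\varrho+1$,
whose centers run from $x'$ to $y'$ in steps shorter than $3\varrho$ and stay within $r+\varrho$ of $x$. We
bound each $\Delta_g(v_j)$ by Proposition~\ref{prop:main}(c) and~\eqref{eq:doubling}, and obtain
\begin{equation}\label{eq:across}
d_g(x',y')\le3(r+\varrho)\left(4\theta+\frac C{m(B(x,r))}\int_{B(x,\Lambda r)}g\,dm\right)
\qquad\text{for all }g\in\cG.
\end{equation}

Multiplying $m$ by a positive constant does not affect~\eqref{eq:doubling}, \eqref{eq:across}, or
Proposition~\ref{prop:main}(c). So we normalize the measures $m$ to give mass $1$ to one fixed ball.
By~\eqref{eq:doubling} they are then uniformly bounded on each ball, and a subsequence converges weak* to a
nonzero Radon measure $\mu$. Again by~\eqref{eq:doubling},
\[
\mu(B(x,2r))\le\liminf m(B(x,2r))\lesssim\limsup m\big(\overline{B(x,r/2)}\big)\le\mu(B(x,r)).
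\]
Thus $\mu$ is doubling.

\begin{proof}[Proof of Theorem~\ref{thm:main}: {\rm(3)} implies {\rm(1)}]
By Lemma~\ref{lem:two}, the measure $\mu$ above is defined, with $\theta=\frac1{80}$. Take $r=d(x,y)$
in~\eqref{eq:across}, note that $d_g(x,y)\le d_g(x',y')+2\varrho$, and pass to the limit. We obtain
$C_3\ge1$ such that
\begin{equation}\label{eq:limit}
d_g(x,y)\le0.18\,r+C_3\,r\fint_{B(x,2\Lambda r)}g\,d\mu\qquad\text{for }g\in\cG,\ r=d(x,y)>0.
\end{equation}

\emph{Step 1: curves avoiding small sets.} Let $\eta=1/(100C_3)$ and $L=25C_3$. Suppose that $r=d(x,y)>0$ and
that $U$ is open with $\mu(U\cap B(x,2\Lambda r))\le\eta\,\mu(B(x,2\Lambda r))$. We claim that some curve
$\gamma$ from $x$ to $y$ satisfies
\begin{equation}\label{eq:avoid}
\ell(\gamma)\le Lr\qquad\text{and}\qquad\ell(\gamma\cap U)\le r/4.
\end{equation}
Let $g_j=\max\{\eta,\min\{1,j\dist(\cdot,X\setminus U)\}\}$. By~\eqref{eq:limit}, $d_{g_j}(x,y)\le r/5$. So
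there are curves $\gamma_j$ from $x$ to $y$ with $\int_{\gamma_j}g_j\,ds\le r/4$, and then
$\ell(\gamma_j)\le Lr$. By the Arzel\`a--Ascoli theorem a subsequence converges, after reparametrization, to
a curve $\gamma$. The functions $g_j$ increase with $j$, and curve integrals of nonnegative continuous
functions are lower semicontinuous. Hence $\int_\gamma g_j\,ds\le r/4$ for each $j$, and~\eqref{eq:avoid}
follows by monotone convergence.

\smallskip
\emph{Step 2: filling the gaps.} Let $f$ be a Borel function bounded above and below by positive constants,
and let $G:=(\cM f)^{1/p}$. We claim that if $p$ is large enough, independently of $f$, then
\begin{equation}\label{eq:Theta}
\Theta:=\sup_{x\ne y}\frac{d_G(x,y)}{G(x)\,d(x,y)}\le4L.
\end{equation}
Note that $\Theta<\infty$. Fix $x\ne y$ and let $r=d(x,y)$. By~\eqref{eq:maxmax} with $t=2^p$, Step~1 applies
to the open set $U=\{G>2G(x)\}$ when $p$ is large. Let $\gamma$ be as in~\eqref{eq:avoid}. The set
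$\gamma^{-1}(U)$ is a union of disjoint, relatively open intervals with end points $a_j<b_j$, where
$\sum_j(b_j-a_j)\le r/4$. Since $x\notin U$, we have $\gamma(a_j)\notin U$ for each $j$, and so
\[
d_G(\gamma(a_j),\gamma(b_j))\le2\Theta\,G(x)\,(b_j-a_j).
\]
Use this bound on finitely many of the intervals and integrate $G$ along the rest of $\gamma$. As $G$ is
bounded, the contribution of the unused intervals can be made arbitrarily small. Therefore
\[
d_G(x,y)\le2G(x)\,Lr+2\Theta\,G(x)\,r/4.
\]
This means that $\Theta\le2L+\Theta/2$, which proves~\eqref{eq:Theta}.

\smallskip
\emph{Step 3: the Poincar\'e inequality.} Let $g$ be a bounded continuous upper gradient of $u$, and let $B$
be a ball of radius $r$. Fix $t>(\fint_{20LB}g^p\,d\mu)^{1/p}$, and apply Step~2 to
$f=g^p\chi_{20LB}+t^p$. Then $G\ge t$ on $X$, and $G\ge g$ on $20LB$ by the continuity of $g$. By the weak type
estimate there is $x\in B$ with $\cM f(x)\le Ct^p$, where $C$ does not depend on $p$. We fix $p$ so large that
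also $2^p\ge C$; then $G(x)\le2t$.

By~\eqref{eq:Theta}, each $y\in B$ is joined to $x$ by a curve $\gamma$ with $\int_\gamma G\,ds\le17Ltr$. Its
length is at most $17Lr$, so it lies in $20LB$. Hence $|u(y)-u(x)|\le17Ltr$ for all $y\in B$. Letting $t$
decrease, we conclude that
\[
\inf_{c\in\mathbb R}\fint_B|u-c|\,d\mu\le17L\,r\left(\fint_{20LB}g^p\,d\mu\right)^{1/p}.
\]
By Keith's theorem, $\mu$ supports a $p$-Poincar\'e inequality.
\end{proof}

\section{Poincar\'e inequalities on metric trees}\label{Sec:5}

The exponent $p=1$ in Theorem~\ref{thm:main2} comes from the following statement, which is not restricted to
trees.

\begin{prop}\label{prop:p1}
If $X$ has the $(0,A_1)$-two-measure property, then the doubling measure $\mu$ constructed in
Section~\ref{Sec:4} supports a $1$-Poincar\'e inequality.
\end{prop}

\begin{proof}
Let $u$ be Lipschitz with a bounded continuous upper gradient $g$. By scaling we may assume that $g\in\cG$.
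It suffices to consider balls $B=B(x,r)$ with $r\le2\diam X$. Let $m$, $k$ and $x'$ be as
in~\eqref{eq:across}. For $y\in B$ and $k\le j\le n+1$, choose $y_j\in V_j$ with $d(y,y_j)<2^{-j}$. For
$j\le n$, both $y_j$ and $y_{j+1}$ lie in $N(v_j)$, where $v_j=(y_j,j)$. Hence
\[
|u(y)-u(x')|\le d_g(x',y_k)+\sum_{j=k}^n2^{1-j}\Delta_g(v_j)+2^{-n}.
\]
The first term is bounded by~\eqref{eq:across} with $\theta=0$. Next,
$\Delta_g(v_j)\le\sum_v\Delta_g(v)\chi_{B_v}(y)$, where the sum runs over the vertices $v$ of level $j$ for
which $B_v$ meets $B$. The corresponding balls $2\Lambda B_v$ lie in $\Lambda B$ and have bounded overlap. So
Proposition~\ref{prop:main}(c) gives $\sum_v\Delta_g(v)\,m(B_v)\lesssim\int_{\Lambda B}g\,dm$. Integrating
over $y\in B$ and summing over $j$, we get
\[
\int_B|u-u(x')|\,dm\lesssim r\int_{\Lambda B}g\,dm+2^{-n}m(B).
\]
Along a further subsequence the numbers $u(x')$ converge to some $c$, and in the limit
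$\int_B|u-c|\,d\mu\lesssim r\int_{2\Lambda B}g\,d\mu$. The doubling property and Keith's theorem complete the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Clearly (2) implies (1). Assume (1), fix $x\ne y$, and consider finitely many branches $T$ off $[x,y]$. Let
$r_T=\min\{h(T),d(x,y)\}$, choose $z_T\in T$ with $d(z_T,p_T)=r_T/2$, and let $E_T$ be the closed half of
$[p_T,z_T]$ that contains $z_T$. The sets $E_T\subset T$ are pairwise disjoint, and $E_T$ is a
$\frac14$-barrier in $B(p_T,r_T)$. Every curve from $x$ to $y$ covers $[x,y]$, and so it spends length at least
$r_T/2$ in this ball. The $\frac14$-barrier condition, which holds by Theorem~\ref{thm:main}, now gives
$\sum_Tr_T\le C\,d(x,y)$. This proves (3).

Assume (3). By Proposition~\ref{prop:p1}, it is enough to verify the two-measure property with $\theta=0$.
Fix a system of nets, a vertex $e$, and distinct $x,y\in N(e)$, and let $d=d(x,y)$. Let $\mathcal V$ be the
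finite set of vertices $v$ with $r_v\le2^{-12}r_e$ for which $250B_v$ meets $[x,y]$. Let $\Gamma$ be the
smallest subtree containing $[x,y]$ and all the sets $N(v)$, $v\in\mathcal V$. Define
\[
\nu_{xy}:=\frac1d\,\mathcal H^1\vert_{[x,y]},\qquad
\sigma_{xy}:=\frac{6000}d\,\mathcal H^1\vert_\Gamma,
\]
where $\mathcal H^1$ is length measure. For $g\in\cG$ we have $d_g(x,y)\le d\int g\,d\nu_{xy}$. If
$v\in\mathcal V$ and $a,b\in N(v)$ are distinct, then $[a,b]\subset\Gamma\cap2B_v$ and $d(a,b)\ge r_v/2$.
Hence
\[
\Delta_g(v)\,\nu_{xy}(250B_v)\le\frac2{r_v}\cdot\frac{3000r_v}d\int_{\Gamma\cap2B_v}g\,d\mathcal H^1
=\int_{2B_v}g\,d\sigma_{xy}.
\]
For the other vertices with $r_v\le2^{-12}r_e$, the left-hand side vanishes.

It remains to bound the length of $\Gamma$. Fix a branch $T$ off $[x,y]$, and let $h=\min\{h(T),d\}$. The set
$\Gamma\cap T$ is covered by the arcs $[p_T,z]$ with $z\in T\cap N(v)$ and $v\in\mathcal V$. Each such arc has
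length at most $1506r_v\le d$, and hence also at most $h$. For each level, the number of points $z$ that occur
is bounded in terms of $D$. So the levels with $r_v\le h$ contribute a total length of at most $C(D)h$. The
nets are nested, so all the points $z$ coming from levels with $r_v>h$ form a single $(h/2)$-separated set.
They lie within distance $h$ of $p_T$, and so they also contribute at most $C(D)h$.

Thus~\eqref{eq:branches} gives $\mathcal H^1(\Gamma)\le(1+C(D)A)\,d$, and $\Gamma$ lies within distance $d$ of
$[x,y]$. Summing $\nu_{xy}$ and $\sigma_{xy}$ over the pairs of points in $N(e)$, we obtain the measures
required in Definition~\ref{def:two}.
\end{proof}

\section{Concluding remarks}\label{Sec:6}

Theorem~\ref{thm:main} shows that the existence of a Poincar\'e measure is decided by a packing estimate along
curves. Unlike the doubling condition, this estimate involves all scales at once. The next example shows that
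this is unavoidable: the existence of such a measure cannot be read off from the blow-ups of the space.

\begin{example}
Let $0<a_j\le1$ for $j\ge1$. At each odd multiple of $2^{-j}$ in $[0,1]$ attach a segment, or tooth, of length
$a_j2^{-j}$. With the length metric, this is a compact doubling tree $X$. For the arc $[0,1]$, the sum
in~\eqref{eq:branches} equals $\frac12\sum_ja_j$. For any arc of length $d$, all but at most four of the
branches are whole teeth attached to an interval of length at most $d$. At most one of these teeth has
$2^{-j}>d$, and for each $j$ with $2^{-j}\le d$ there are at most $2^{j+1}d$ of them. So the sum is at most
$(5+2\sum_ja_j)\,d$. By Theorem~\ref{thm:main2}, $X$ carries a Poincar\'e measure if and only if
$\sum_ja_j<\infty$.

Whenever $a_j\to0$, every pointed Gromov--Hausdorff limit of spaces $(X,d/r_i,x_i)$ with $r_i\to0$ is a union
of at most three segments or rays issuing from one point. Length measure on such a limit is doubling and
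supports a $1$-Poincar\'e inequality, with absolute constants. Yet for $a_j=1/j$ the space $X$ carries no
Poincar\'e measure.
\end{example}

Two questions are left open. First, outside the class of trees we do not identify the best exponent $p$, and
it would be interesting to characterize the spaces that carry a doubling measure supporting a $p$-Poincar\'e
inequality for a prescribed $p$. Second, the proof of Theorem~\ref{thm:main2} shows that in a tree it is
enough to test the barrier condition on pairwise disjoint barriers. Does the case $N=1$ of
Definition~\ref{def:barrier} suffice in every complete doubling geodesic space?

\end{document}
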